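\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Liouville handles can be attached up to codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $n\ge3$, every almost complex structure on a compact $2n$-manifold built from handles of index at most $2n-3$ comes, up to homotopy, from a Liouville domain. This extends Eliashberg's existence theorem beyond the index $n$, without changing the manifold. More generally, any almost complex surgery of codimension at least three on any contact manifold is realized by a Liouville cobordism. We also show that every open almost complex manifold of dimension at least four becomes a Liouville manifold after multiplication by $\R^2$, and that the product of a Liouville domain with a closed surface of large genus is a Liouville domain.
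\end{abstract}

\maketitle

\section{Introduction}

Compact exact symplectic manifolds with convex boundary, or \emph{Liouville domains}, are of two kinds: those that can be deformed to \emph{Weinstein} domains and those that cannot. For the first kind, existence is a matter of differential topology. By a theorem of Eliashberg \cite{Eli90a,CE12}, a compact manifold of dimension $2n\ge6$ is a Weinstein domain exactly when it is almost complex and can be built from handles of index at most $n$. McDuff \cite{McD91} discovered that a Liouville domain can violate this bound on the indices. In high dimensions no other restriction is known to take its place (see \cite{Gir17}), but there has been no existence theorem in the range above $n$ either. So one asks which almost complex manifolds with boundary are Liouville domains. Our first result gives the answer whenever the two highest indices that could occur, $2n-2$ and $2n-1$, are absent.

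\begin{thmintro}\label{thm:domain}
Let $M$ be a compact manifold of dimension $2n\ge6$ that has a handle decomposition with handles of index at most $2n-3$. Then every almost complex structure on $M$ is homotopic to one compatible with a Liouville domain structure. This applies in particular if $M$ is connected and the pair $(M,\partial M)$ is $2$-connected.
\end{thmintro}

The theorem is new for every $n\ge4$. It applies to $S^{2n-3}\times D^3$, to any closed $2$-connected almost complex manifold with an open ball removed, such as $SU(3)$ or $G_2$, and to the complement of a tubular neighbourhood of a line in $\C P^n$. Indeed, any closed almost complex manifold of dimension at least six becomes a Liouville domain once its handles of index at most $2$ are removed. The bound $2n-3$ is optimal in dimension four, since $S^2\times D^2$ is not a Liouville domain \cite{Eli90b}.

Earlier Liouville domains with homology above the middle degree come from special geometric or dynamical models. After McDuff's examples came those of Geiges \cite{Gei94} and Mitsumatsu \cite{Mit95}, those of Massot, Niederkr\"uger and Wendl \cite{MNW13} in all dimensions, and those of Huang \cite{Hua20}. Further examples are obtained from these by taking products and attaching Weinstein handles, as in the work of Bowden, Gironella, Moreno and Zhou \cite{BGMZ}. In each case the smooth manifold is dictated by the model. In Theorem~\ref{thm:domain}, both the manifold and the almost complex structure are given in advance.

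The proof proceeds one handle at a time, so what we really establish is the following relative statement.

\begin{thmintro}\label{thm:cobordism}
Let $(Y,\xi)$ be a closed contact manifold of dimension $2n-1\ge5$, possibly empty. Let $M$ be a cobordism obtained from $[0,1]\times Y$ by attaching handles of index at most $2n-3$, and let $J$ be an almost complex structure on $M$ adapted to $\xi$ along $\{0\}\times Y$. Then $M$ is a Liouville cobordism with concave boundary $(Y,\xi)$, in the homotopy class of $J$ relative to $Y$.
\end{thmintro}

The closest earlier result is the $h$-principle of Eliashberg and Murphy \cite{EM23}, which is also an ingredient of our proof. It allows handles of all indices and prescribes the convex end, but it requires a non-empty \emph{overtwisted} concave end. For this reason it does not by itself produce a Liouville domain or a fillable contact manifold. In Theorem~\ref{thm:cobordism} the concave end is arbitrary, and the contact structure on the convex end is an output.

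\subsection*{Contact surgery}
The surgery of Eliashberg and Weinstein \cite{Eli90a,Wei91} is performed on isotropic spheres, whose codimension in $Y^{2n-1}$ is at least $n$. Theorem~\ref{thm:cobordism} lowers the codimension to three, and keeps the properties that make this surgery useful. As in \cite{BGMZ}, a contact manifold is called \emph{algebraically tight} if its contact homology is non-zero. Such manifolds are tight.

\begin{corintro}\label{cor:surgery}
Let $Y'$ be obtained from a closed contact manifold $(Y,\xi)$ of dimension at least five by surgery on a sphere of codimension at least three. Assume that the trace carries an almost complex structure adapted to $\xi$. Then $Y'$ has a contact structure $\xi'$, in the induced almost contact class, that is Liouville fillable, strongly fillable or algebraically tight whenever $\xi$ has the same property.
\end{corintro}

This is a contact counterpart of the surgery theorem for positive scalar curvature of Gromov--Lawson and Schoen--Yau \cite{GL80,SY79}, in the same range of codimensions. Contact surgeries of high index were also used by Conway and Etnyre \cite{CoE20}. Theirs undo Weinstein surgeries, so the associated Liouville cobordism runs in the opposite direction.

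\subsection*{Open manifolds and stabilization}
A \emph{Liouville manifold} is an exact symplectic manifold whose Liouville field is complete and which is exhausted by Liouville domains. These are the convex symplectic manifolds of Eliashberg and Gromov \cite{EG91}.

\begin{thmintro}\label{thm:open}
Let $V$ be a manifold of dimension $2n\ge6$ with an exhausting Morse function whose critical points have index at most $2n-3$. Then every almost complex structure on $V$ is homotopic to one compatible with a Liouville manifold structure. This applies in particular in the following cases:
\begin{enumerate}
\item $V=U\times\R^2$, where $U$ is any connected non-compact manifold without boundary;
\item $V$ is the total space of a vector bundle of rank at least $3$ over a closed manifold.
\end{enumerate}
\end{thmintro}

Likewise, by Theorem~\ref{thm:domain}, $N\times D^2$ is a Liouville domain for every compact connected almost complex manifold $N$ of dimension at least four with non-empty boundary. Thus, after a single stabilization, the existence problem has a complete answer.

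\subsection*{The two remaining indices}
We do not know whether Theorem~\ref{thm:domain} remains true for $n\ge3$ when handles of index $2n-2$ or $2n-1$ are allowed. Our handle construction stops short of them (Remark~\ref{rem:limit}). By a different argument, based on the Bourgeois construction \cite{Bou02}, we obtain a family of prescribed manifolds in this range. Write $\Sigma_g$ for the closed oriented surface of genus $g$.

\begin{thmintro}\label{thm:product}
If $F$ is a Liouville domain, then $\Sigma_g\times F$ is a Liouville domain for all sufficiently large $g$.
\end{thmintro}

Iterating, we find Liouville structures on
\[
\Sigma_{g_1}\times\dots\times\Sigma_{g_{n-1}}\times D^2
\qquad\text{and}\qquad
\Sigma_{g_1}\times\dots\times\Sigma_{g_{n-1}}\times S^1\times[-1,1]
\]
for suitable genera. These have homology in degrees $2n-2$ and $2n-1$ respectively. For related four-dimensional constructions from taut foliations, see \cite{Mas24}.

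\subsection*{Overview of proofs}
Our construction uses a two-dimensional factor, as do those of \cite{BGMZ}. There, such a factor supplies contact manifolds whose tightness survives surgery. Moreover, in \cite[Section 6]{BGMZ}, a non-Weinstein domain is multiplied by $D^2$, and the boundary of the product is reshaped by attaching handles. Here the two-dimensional factor is part of the handle itself.

\smallskip
\textit{The handle.} The theorem of Eliashberg and Murphy, applied in dimension $2n-2$, gives a Liouville cobordism $X$ with a single handle of any index up to $2n-3$. Its concave end $K$ is overtwisted. We use $X\times D^2$ as a handle, with attaching region $K\times D^2$.

\smallskip
\textit{The attaching map.} If the disc is large, then $K\times D^2$ is overtwisted \cite{CMP19}, and it cannot be attached to a tight manifold. If the disc is small, then $K\times D^2$ is tight \cite{HMP20}, a fact that also follows from the tightness of Bourgeois manifolds \cite{AZ24}. The $h$-principle for contact embeddings of codimension two \cite{CPP21,HH19} places $K$ in the required position in $Y$, with no control on the size of its neighbourhood. The point is that no control is needed, because $X\times D^2$ is convex along $X\times\partial D^2$ however small the disc is.

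\smallskip
For Theorem~\ref{thm:product}, we write a positive function on $F$ as a sum of Poisson brackets and realize each bracket as curvature on one handle of $\Sigma_g$. This is an infinitesimal version of the commutator arguments used for flat symplectic bundles, as in \cite{KM05}. The Bourgeois construction provides the brackets near $\partial F$.

\subsection*{Outline of Paper}
Section~\ref{sec:formal} states the $h$-principles that we use and adapts them to framed submanifolds. Section~\ref{sec:thin} constructs the handles. Section~\ref{sec:existence} contains the proofs of Theorems~\ref{thm:domain}, \ref{thm:cobordism} and~\ref{thm:open} and of Corollary~\ref{cor:surgery}. Theorem~\ref{thm:product} is proved in Section~\ref{sec:product}.

\section{Formal structures and $h$-principles}\label{sec:formal}

Manifolds are oriented, and contact structures are positive and cooriented. On $\C$ we put
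\[
\rho=|z|^2,\qquad \lambda_\C=\tfrac12(x\,dy-y\,dx),\qquad D_\eps=\{\rho\le\eps\}.
\]
The Liouville field of $\lambda_\C$ is $\rho\,\partial_\rho$.

\subsection{Formal cobordisms}
A \emph{cobordism} is a compact manifold $M$ with $\partial M=\partial_+M\sqcup-\partial_-M$. A \emph{Liouville form} on $M$ is a $1$-form $\lambda$ such that $d\lambda$ is symplectic and the vector field $Z$ defined by $\iota_Zd\lambda=\lambda$ points inwards along $\partial_-M$ and outwards along $\partial_+M$. A Liouville domain is the case $\partial_-M=\emptyset$.

An \emph{almost contact structure} on $Y$ is a cooriented hyperplane field with a conformal symplectic structure. Up to contractible choices, which we suppress, this is the same as a complex structure on $\R\oplus TY$. Thus an almost complex structure $J$ on $M$ induces almost contact structures on $\partial_\pm M$, and an almost complex structure on $[0,1]\times Y$ is a path of almost contact structures on $Y$. We say that $J$ is \emph{adapted} to a contact structure on $\partial_\pm M$ if it induces the underlying almost contact structure.

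\begin{definition}
A \emph{formal cobordism} from $(Y,\xi)$ is a cobordism $M$ with $\partial_-M=Y$, together with an almost complex structure $J$ adapted to $\xi$. A Liouville form $\lambda$ \emph{realizes} it if $\ker\lambda|_Y=\xi$ and a $d\lambda$-compatible almost complex structure is homotopic to $J$ through structures adapted to $\xi$.
\end{definition}

\begin{remark}\label{rem:stack}
Suppose that the convex end of one Liouville cobordism is contactomorphic to the concave end of another. After multiplying the second Liouville form by a large constant, the two can be glued by inserting a piece of symplectization. This piece can be made as long as we wish, and the first form is unchanged.
\end{remark}

\subsection{Results that we quote}

\begin{theorem}[{Eliashberg \cite{Eli90a}, \cite[Chapter 13]{CE12}}]\label{thm:E}
A formal cobordism of dimension $2n\ge6$ that is built on its negative end from handles of index at most $n$ is realized by a Liouville form.
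\end{theorem}

\begin{theorem}[Borman--Eliashberg--Murphy \cite{BEM15}]\label{thm:BEM}
Every almost contact structure on a closed manifold is homotopic to an overtwisted contact structure.
\end{theorem}

\begin{theorem}[{Eliashberg--Murphy \cite[Theorem 1.1]{EM23}}]\label{thm:EM}
Let $X$ be a connected cobordism of dimension at least six with both ends non-empty. Let $J$ be an almost complex structure on $X$ adapted to contact structures $\zeta_\pm$ on $\partial_\pm X$, with $\zeta_-$ overtwisted. Then $X$ has a Liouville form that induces $\zeta_\pm$ and whose compatible almost complex structures are homotopic to $J$.
\end{theorem}

A \emph{formal contact embedding} of $(K,\zeta)$ into $(Y,\xi)$ is a smooth embedding $f$ together with a path of bundle monomorphisms $F_s\colon TK\to f^*TY$, $s\in[0,1]$, such that $F_0=df$ and $F_1$ pulls the almost contact structure of $\xi$ back to that of $\zeta$. It is \emph{genuine} if $F_s=df$ for all $s$.

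\begin{theorem}[Casals--Pancholi--Presas \cite{CPP21}, Honda--Huang \cite{HH19}]\label{thm:CPP}
Let $K$ and $Y$ be closed contact manifolds with $\dim Y=\dim K+2\ge5$. Every formal contact embedding of $K$ into $Y$ is homotopic, through formal contact embeddings, to a genuine one.
\end{theorem}

\subsection{Formal tubes}
We need Theorem~\ref{thm:CPP} with a normal framing carried along. Fix a closed manifold $K$ with a contact form $\alpha_K$, and give $K\times\C$ the contact structure
\[
\xi_K=\ker(\alpha_K+\lambda_\C).
\]

\begin{definition}
A \emph{formal tube} in $(Y,\xi)$, where $\dim Y=\dim K+2$, is a pair $(\iota,\eta)$. Here $\iota\colon K\times D_\eps\to Y$ is an orientation-preserving embedding, and $\eta=(\eta_s)_{s\in[0,1]}$ is a path of almost contact structures on $K\times D_\eps$ from $\iota^*\xi$ to $\xi_K$. The tube is \emph{genuine} if $\iota$ is a contact embedding and $\eta$ is constant. In a homotopy of formal tubes, $\eps$ is allowed to decrease.
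\end{definition}

\begin{lemma}\label{lem:tube}
If $Y$ is closed and $\dim Y\ge5$, then every formal tube in $(Y,\xi)$ is homotopic to a genuine one.
\end{lemma}

\begin{proof}
Let $f$ be the restriction of $\iota$ to $K=K\times\{0\}$. The group of orientation-preserving linear automorphisms acts transitively on linear almost contact structures. By path lifting, there are bundle isomorphisms
\[
G_s\colon TK\oplus\R^2\to f^*TY,\qquad G_0=d\iota|_K,\qquad G_s^*\xi=\eta_s|_K.
\]
Conversely, consider a pair $(f,G_s)$ such that $G_0|_{TK}=df$ and $G_1^*\xi=\xi_K|_K$. It determines a formal tube up to a contractible choice, because tubular neighbourhoods with a given normal framing form a contractible space and $K\times D_\eps$ retracts to $K$. It therefore suffices to deform the pair $(f,G_s)$.

The monomorphisms $F_s=G_s|_{TK}$ make $f$ a formal contact embedding. Theorem~\ref{thm:CPP} gives a homotopy $(f^t,F^t_s)$ from it to a genuine one. An extension of $F_1^t$ to an isomorphism of almost contact bundles amounts to a trivialization of its conformal symplectic normal bundle. Such a trivialization is given for $t=0$, so it can be continued to all $t$. This defines $G_1^t$. Restriction from bundle isomorphisms to monomorphisms of $TK$ is a fibration. Hence the isomorphisms already defined on $\{t=0\}\cup\{s=1\}$ extend to a family $G_s^t$ with $G_s^t|_{TK}=F_s^t$.

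For $t=1$ we have $G_s^1|_{TK}=df^1$ for all $s$, so $G_s^1$ is just a path of normal framings of $f^1$. We contract this path to its endpoint $G_1^1$. We are left with a contact embedding and a trivialization of its conformal symplectic normal bundle. By the neighbourhood theorem for contact submanifolds \cite[Section 2.5]{Gei08}, these are induced by a contact embedding of $(K\times D_\eps,\xi_K)$ for some $\eps>0$.
\end{proof}

We also need to split off the normal direction from an almost complex structure.

\begin{lemma}\label{lem:split}
Let $X$ be a compact connected manifold of dimension $2m$ with non-empty boundary. Every almost complex structure $J$ on $X\times D^2$ is homotopic to $J_X\oplus i$ for some almost complex structure $J_X$ on $X$.
\end{lemma}

\begin{proof}
It is enough to work along $X\times\{0\}$, and we may assume that $J$ is orthogonal for a product metric. Let $e_1,e_2$ be the standard frame of $TD^2$. Then $Je_1$ is a section of the unit sphere bundle of $TX\oplus\R e_2$, whose fibre is $S^{2m}$. Since $X$ has the homotopy type of a complex of dimension at most $2m-1$, this section is homotopic to $e_2$. The map
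\[
SO(2m+2)/U(m+1)\to S^{2m},\qquad J\mapsto Je_1,
\]
is a fibre bundle, so the homotopy lifts to a homotopy of $J$. At its end we have $Je_1=e_2$, and then $J$ preserves $TX$.
\end{proof}

\section{Thin handles}\label{sec:thin}

\subsection{Attaching a cobordism times a disc}
Let $(Y,\xi)$ be a closed contact manifold of dimension $2n-1$. Let $(X,\lambda_X)$ be a Liouville cobordism of dimension $2n-2$ with a compatible almost complex structure $J_X$. Put $K=\partial_-X$ and $\alpha_K=\lambda_X|_K$. A formal tube $(\iota,\eta)$ for $(K,\alpha_K)$ in $Y$ determines a formal cobordism from $(Y,\xi)$,
\[
M(\iota,\eta)=([0,1]\times Y)\cup_\iota(X\times D_\eps),
\]
where $K\times D_\eps$ is glued to $\{1\}\times Y$ and corners are rounded. Its almost complex structure is $J_X\oplus i$ on $X\times D_\eps$. On $[0,1]\times Y$ it is given by any path of almost contact structures on $Y$ that starts at $\xi$ and restricts to $\eta$ on the tube.

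The choice of this path does not affect the homotopy class, because $M(\iota,\eta)$ deformation retracts to the union of $\{0\}\times Y$, $[0,1]\times\iota(K\times D_\eps)$ and $X\times D_\eps$. By isotopy extension, homotopic formal tubes give the same formal cobordism, up to diffeomorphism and homotopy relative to $\{0\}\times Y$.

\begin{proposition}\label{prop:attach}
If the tube $(\iota,\eta)$ is genuine, then $M(\iota,\eta)$ is realized by a Liouville form, whatever the value of $\eps>0$.
\end{proposition}

\begin{proof}
After decreasing $\eps$, choose a contact form $\alpha$ for $\xi$ with $\iota^*\alpha=\alpha_K+\lambda_\C$. The Liouville flow gives a collar $[0,\sigma]_s\times K\subset X$ on which $\lambda_X=e^s\alpha_K$. Consider the embedding
\[
\Theta\colon[-\sigma,\sigma]\times K\times D_{e^{-\sigma}\eps}\to\R\times Y,\qquad
\Theta(s,x,z)=\bigl(s,\iota(x,e^{-s/2}z)\bigr).
\]
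It satisfies
\begin{equation}\label{eq:match}
\Theta^*(e^s\alpha)=e^s\bigl(\alpha_K+e^{-s}\lambda_\C\bigr)=e^s\alpha_K+\lambda_\C.
\end{equation}

Fix $\delta>0$ with $4\delta<e^{-\sigma}\eps$. In the $(s,\rho)$-plane, round the concave corner of the region $\{s\le0\}\cup\{\rho\le\delta\}$ to obtain a region $R$ with smooth boundary. Do this so that $\partial R$ agrees with $\{s=0\}$ for $\rho\ge3\delta$, agrees with $\{\rho=\delta\}$ for $s\ge\sigma/2$, and has an outward normal with non-negative components everywhere. Define
\begin{align*}
M_1&=([-1,0]\times Y)\cup\Theta\bigl(\{0\le s<\sigma,\ \rho\le4\delta,\ (s,\rho)\in R\}\bigr)\subset\R\times Y,\\
M_2&=\bigl(X\setminus([0,\sigma/2]\times K)\bigr)\times D_\delta.
\end{align*}
Glue these by $\Theta$ along $(\sigma/2,\sigma)\times K\times D_\delta$. By \eqref{eq:match}, the forms $e^s\alpha$ on $M_1$ and $\lambda_X+\lambda_\C$ on $M_2$ define a $1$-form $\lambda$ on the union, and $d\lambda$ is symplectic.

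The Liouville field $Z$ points inwards along $\{-1\}\times Y$. We check that it points outwards along the rest of the boundary.
\begin{itemize}
\item Along the part of $\{0\}\times Y$ that remains in the boundary, $Z=\partial_s$.
\item Along the part lying over $\partial R$, we have $Z=\partial_s+\rho\,\partial_\rho$. Both components are positive, so $Z$ is positively transverse to $\partial R$.
\item On $M_2$ we have $Z=Z_X+\rho\,\partial_\rho$, where $Z_X$ is the Liouville field of $X$. This points outwards along both faces $\{\rho=\delta\}$ and $\partial_+X\times D_\delta$, hence also after the corner between them is rounded.
\end{itemize}
The union is diffeomorphic to $M(\iota,\eta)$. The form $d\lambda$ is that of the symplectization of $\xi$ on the collar and is the product form on the handle. Since $\eta$ is constant, $\lambda$ realizes $M(\iota,\eta)$.
\end{proof}

\subsection{Handles above the middle index}

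\begin{proposition}\label{prop:handle}
Let $n<k\le2n-3$, and let $(Y,\xi)$ be a closed contact manifold of dimension $2n-1$. Every formal cobordism $(M,J)$ from $(Y,\xi)$ that consists of a single handle of index $k$ is realized by a Liouville form.
\end{proposition}

\begin{proof}
The hypothesis forces $n\ge4$. Put $l=2n-2-k$, so that $l\ge1$. Let $\varphi\colon S^{k-1}\times D^{l+2}\to Y$ be the attaching map of the handle.

\smallskip
\textbf{Step 1: rewriting the handle.} Let $K=S^{k-1}\times S^l$, and fix a disc $D^l\subset S^l$. Let $X$ be the cobordism obtained from $[0,1]\times K$ by attaching a $k$-handle $D^k\times D^l$ along $\{1\}\times S^{k-1}\times D^l$. It is connected and has dimension $2n-2\ge6$. Its negative end is $K$. Its positive end is
\[
(D^k\times S^{l-1})\cup(S^{k-1}\times D^l)=S^{2n-3},
\]
and in particular is non-empty.

Let $e\colon S^l\times D^2\to\operatorname{int}D^{l+2}$ be an orientation-preserving tubular neighbourhood of a standard sphere, and put
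\[
\iota=\varphi\circ(\mathrm{id}\times e)\colon K\times D^2\to Y.
\]
We claim that, relative to $\{0\}\times Y$,
\begin{equation}\label{eq:diffeo}
M\cong([0,1]\times Y)\cup_\iota(X\times D^2).
\end{equation}
On the right-hand side, the piece $[0,1]\times K\times D^2$ can be absorbed into the collar. What remains is the $k$-handle $D^k\times(D^l\times D^2)$, attached by $\varphi\circ(\mathrm{id}\times e|_{D^l\times D^2})$. The map $e|_{D^l\times D^2}$ is an orientation-preserving embedding of a disc into $D^{l+2}$, so it is isotopic to a standard one. Hence this attaching map is isotopic to $\varphi$, which proves \eqref{eq:diffeo}.

\smallskip
\textbf{Step 2: a Liouville form on the core.} By Lemma~\ref{lem:split}, the restriction of $J$ to $X\times D^2$ is homotopic to $J_X\oplus i$. By Theorem~\ref{thm:BEM}, we may homotope $J_X$ so that it is adapted to overtwisted contact structures on both ends of $X$. By Theorem~\ref{thm:EM}, after a further homotopy, $J_X$ is compatible with $d\lambda_X$ for some Liouville form $\lambda_X$ on $X$. Put $\alpha_K=\lambda_X|_K$.

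Extend these homotopies to a homotopy of $J$ on $M$ that is constant along $\{0\}\times Y$. Now $J=J_X\oplus i$ on $X\times D^2$. The restriction of $J$ to $[0,1]\times\iota(K\times D^2)$ is a path $\eta$ of almost contact structures from $\iota^*\xi$ to $\xi_K$. Thus $(\iota,\eta)$ is a formal tube, and $(M,J)=M(\iota,\eta)$.

\smallskip
\textbf{Step 3: attaching the handle.} By Lemma~\ref{lem:tube}, the tube $(\iota,\eta)$ is homotopic to a genuine tube, defined on $K\times D_\eps$ for some $\eps>0$. This homotopy does not change the formal cobordism. Proposition~\ref{prop:attach} realizes it by a Liouville form.
\end{proof}

\begin{remark}\label{rem:limit}
The order of the choices matters. The form $\lambda_X$ is chosen first, then the embedding of $K$, and only then the size of the disc. The bound on $k$ comes from the requirement that $\partial_+X$ be non-empty. To supply a cell of dimension $2n-2$, the core $X$ would need a component with only concave boundary, and Stokes' theorem rules this out.
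\end{remark}

\section{Existence of Liouville structures}\label{sec:existence}

\begin{proof}[Proof of Theorem~\ref{thm:cobordism}]
We use induction on the number of handles. If there are none, a piece of the symplectization of $(Y,\xi)$ realizes $(M,J)$.

Otherwise write $M=M'\cup M''$, where $M''$ is the elementary cobordism given by the last handle. By induction, $(M',J|_{M'})$ is realized by a Liouville form $\lambda'$. By homotopy extension, we may assume that $J$ is compatible with $d\lambda'$ on $M'$ and is adapted to the contact structure $\xi'$ that $\lambda'$ induces on $\partial_+M'$. Then $(M'',J|_{M''})$ is a formal cobordism from $(\partial_+M',\xi')$.

If its handle has index at most $n$, it is realized by Theorem~\ref{thm:E}. If not, it is realized by Proposition~\ref{prop:handle}. In either case the homotopy of almost complex structures stays adapted to $\xi'$ along $\partial_+M'$. So gluing as in Remark~\ref{rem:stack} gives a Liouville form that realizes $(M,J)$.
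\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:domain}]
The first assertion is the case $Y=\emptyset$ of Theorem~\ref{thm:cobordism}. For the second, we use Wall's theorem \cite{Wal71}: if $(M,\partial M)$ is $r$-connected and $r\le\dim M-4$, then $M$ is obtained from a collar of $\partial M$ by attaching handles of index greater than $r$. Take $r=2$. The dual handle decomposition has handles of index at most $2n-3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:surgery}]
Let $\dim Y=2n-1$. The trace of a surgery on a sphere of codimension $c$ consists of one handle of index $2n-c$. For $c\ge3$, Theorem~\ref{thm:cobordism} makes it a Liouville cobordism from $(Y,\xi)$ to some $(Y',\xi')$. Gluing it to a Liouville or strong filling of $\xi$ gives a filling of $\xi'$ of the same kind. The cobordism also induces a unital algebra map from the contact homology of $\xi'$ to that of $\xi$ \cite{Par19}. So the former is non-zero if the latter is; compare \cite[Section 3]{BGMZ}.
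\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
Choose regular values $c_1<c_2<\cdots$ of the Morse function tending to infinity, and let $V_j$ be the corresponding sublevel sets. Theorem~\ref{thm:domain} makes $V_1$ a Liouville domain. Theorem~\ref{thm:cobordism} and Remark~\ref{rem:stack} extend the Liouville form successively from $V_j$ to $V_{j+1}$. At each stage the almost complex structure on $V_j$ is left unchanged, so the homotopies combine to a homotopy on $V$.

When extending from $V_j$, we insert a piece of symplectization that the Liouville flow takes at least unit time to cross. Then no trajectory leaves every $V_j$ in finite positive time. Backward trajectories stay in a compact set $V_j$. Hence the Liouville field is complete.

It remains to check the two special cases. In the first, $U$ has an exhausting Morse function $\phi$ without local maxima. Then $\phi+|z|^2$ is an exhausting Morse function on $U\times\R^2$ with indices at most $\dim U-1=2n-3$. In the second, add the squared fibre norm to a Morse function on the base. The indices are at most the dimension of the base, which is at most $2n-3$.
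\end{proof}

\section{Products with surfaces}\label{sec:product}

Let $(F,\lambda)$ be a connected Liouville domain of dimension $2m\ge2$, and put $\omega=d\lambda$. On a collar of $\partial F$ write $\lambda=r\alpha$, where $\alpha=\lambda|_{\partial F}$ and $r\le1$, so that $Z=r\partial_r$. A function $u$ on $F$ is \emph{conical} if $Zu=u$ near $\partial F$. We fix the sign of the Poisson bracket by
\[
\{u,v\}\,\omega^m=-m\,du\wedge dv\wedge\omega^{m-1}.
\]
The bracket of two conical functions is conical.

Let $\theta_i$ be $1$-forms on a surface $\Sigma$, let $w_i$ be functions on $F$, and consider the $1$-form $A=\sum_iw_i\theta_i$ on $\Sigma\times F$. Any product of three $1$-forms pulled back from $\Sigma$ vanishes. Expanding, we therefore get
\begin{equation}\label{eq:curv}
(\omega+dA)^{m+1}=(m+1)\,\omega^m\wedge R_A,\qquad
R_A=\sum_iw_i\,d\theta_i+\sum_{i<j}\{w_i,w_j\}\,\theta_i\wedge\theta_j.
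\end{equation}
So $\omega+dA$ is symplectic exactly where $R_A$ does not vanish.

\begin{lemma}\label{lem:brackets}
There are conical functions $u_1,v_1,\dots,u_N,v_N$ on $F$ such that $\sum_i\{u_i,v_i\}$ is positive everywhere.
\end{lemma}

\begin{proof}
We begin near the boundary. By Giroux \cite{Gir02}, the contact structure on $\partial F$ is supported by an open book. By Bourgeois \cite{Bou02}, there are then a contact form $\alpha'$ for this structure and functions $\Phi'_1,\Phi'_2$ on $\partial F$ such that $\alpha'+\Phi'_1\,dq_1-\Phi'_2\,dq_2$ is a contact form on $\partial F\times T^2$. When $m=1$, one takes $(\Phi_1',\Phi_2')$ to be a diffeomorphism from each boundary circle to the unit circle. Dividing by the positive function $\alpha'/\alpha$, we obtain a contact form
\[
\alpha+\Phi_1\,dq_1+\Phi_2\,dq_2.
\]
Let $u_1,v_1$ be functions on $F$ that equal $r\Phi_1$ and $r\Phi_2$ on the collar. There, $\lambda+u_1\,dq_1+v_1\,dq_2$ is the symplectization of this contact form. By \eqref{eq:curv}, the bracket $\{u_1,v_1\}$ has no zeros on the collar. Changing the sign of $\Phi_2$ on some components of $\partial F$, we may assume that it is positive there.

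Next we compute its integral. For $t$ close to $1$, let $F_t\subset F$ be the subdomain bounded by $\{r=t\}$. By Stokes' theorem and homogeneity,
\[
\int_{F_t}\{u_1,v_1\}\,\omega^m=-m\int_{\partial F_t}u_1\,dv_1\wedge\omega^{m-1}=c\,t^{m+1}
\]
for a constant $c$. The left-hand side is strictly increasing in $t$, so $c>0$. Hence there is a positive function $h$ on $F$ that equals $\{u_1,v_1\}$ near $\partial F$ and satisfies $\int_Fh\,\omega^m=c$.

The form $(h-\{u_1,v_1\})\,\omega^m$ has compact support in the interior of $F$ and has integral zero. As $F$ is connected, it is the differential of a $(2m-1)$-form with compact support in the interior. Wedging with $\omega^{m-1}$ is a bundle isomorphism from $1$-forms to $(2m-1)$-forms, so
\[
(h-\{u_1,v_1\})\,\omega^m=m\,d\tau\wedge\omega^{m-1}
\]
for a $1$-form $\tau$ with compact support in the interior. Using a partition of unity and cut-off coordinate functions, write $\tau=\sum_{i=2}^Nv_i\,du_i$, where all $u_i$ and $v_i$ vanish near $\partial F$. Then $m\,d\tau\wedge\omega^{m-1}=\sum_{i\ge2}\{u_i,v_i\}\,\omega^m$, and so $h=\sum_{i\ge1}\{u_i,v_i\}$.
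\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
We may assume that $F$ is connected. Take $u_i,v_i$ as in Lemma~\ref{lem:brackets}, put $h=\sum_i\{u_i,v_i\}$, and let $g\ge N$. Then $\Sigma_g$ contains $N$ disjoint one-holed tori. Choose closed $1$-forms $a_i,b_i$ supported in the $i$-th of them, with $\int a_i\wedge b_i=1$. Choose also an area form $\nu$ on $\Sigma_g$ of total area $1$, and $1$-forms $\gamma_i$ with $d\gamma_i=\nu-a_i\wedge b_i$. For $\eps>0$, set
\[
A=\eps\sum_i(u_ia_i+v_ib_i)+\eps^2\sum_i\{u_i,v_i\}\,\gamma_i.
\]
The forms $a_i,b_i$ are closed, and their supports are disjoint for different $i$. So \eqref{eq:curv} gives
\[
R_A=\eps^2\sum_i\{u_i,v_i\}\,(a_i\wedge b_i+d\gamma_i)+O(\eps^3)=\eps^2h\,\nu+O(\eps^3),
\]
uniformly on $\Sigma_g\times F$. As $h>0$, the form $d(\lambda+A)$ is symplectic for small $\eps$.

All coefficients of $A$ are conical. Near $\Sigma_g\times\partial F$ we thus have $\mathcal L_ZA=A$ and $\iota_ZA=0$, whence $\iota_Z\,d(\lambda+A)=\lambda+A$. So the Liouville field of $\lambda+A$ equals $Z$ near the boundary, and it points outwards.
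\end{proof}

\end{document}
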